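\documentclass[11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\eps}{\varepsilon}

\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}[lem]{Proposition}
\renewcommand{\proofname}{\textnormal{\textsc{Proof}}}
\newcommand{\step}[1]{\medskip\noindent\textsc{#1}}

\begin{document}

\begin{center}
{\huge\bf Simple Lyapunov spectrum for generic convex Hamiltonian systems.\par}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}
\bigskip

In a chaotic system without symmetries, all Lyapunov exponents are expected to have multiplicity one. For products of independent random matrices, this goes back to \cite{GR,GM}. For H\"older cocycles over hyperbolic maps, it was established by Bonatti and Viana \cite{BV} and by Avila and Viana \cite{AV1} under an assumption of \textit{fiber bunching}: the cocycle has to distort angles more slowly than the base contracts its stable sets. This assumption provides the holonomies on which the proofs rest. Viana \cite{V} removed it from the weaker statement that the largest and the smallest exponents are generically distinct, and conjectured that simplicity is generic in the same generality. The conjecture was confirmed for fiber bunched cocycles in \cite{BPV}. The H\"older regularity matters, since the Oseledets splitting of a generic continuous cocycle is dominated or trivial \cite{BoV}.

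For a geodesic flow, the cocycle is the derivative of the flow, and fiber bunching turns into a restriction on the curvature. The best result we know is due to Mitsutani \cite{Mi}: the spectrum is simple for an open and dense set of metrics among those whose curvature is negative and strictly $1/4$-pinched. Many negatively curved manifolds carry no such metric, for example the compact complex hyperbolic manifolds of complex dimension at least two \cite{YZ}.

The present paper removes the pinching and the bunching. We prove that the spectrum is generically simple on all the basic sets of a convex Hamiltonian system, on energy levels where the velocity does not vanish. Genericity is understood in the sense of Ma\~n\'e: only potentials are added to the Hamiltonian, which for a Riemannian metric amounts to conformal changes. We also prove that simplicity holds on an open and dense set of H\"older cocycles over a subshift of finite type, as Viana's conjecture predicts.

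The perturbations come from the normal form of Aslani and Bernard \cite{AB}. Along a short orbit segment, it turns the addition of a potential into an arbitrary change of the matrix in a Jacobi equation. We apply it, with the control argument of Rifford and Ruggiero \cite{RR}, along homoclinic orbits. What has to be perturbed is given by a new criterion, obtained by running the argument of \cite{V} on a single Oseledets subspace instead of the whole fiber. The restriction of the cocycle to such a subspace is only measurable, but it has one exponent, and this is enough to produce holonomies. These holonomies are implicit in Ruelle's perturbation theorem \cite{Ru} and are used in measure rigidity, see \cite{BEFR}. The other borrowed ingredients are Ledrappier's invariance principle \cite{L} and the shadowing of orbits in Lyapunov frames, as in \cite{KM,Ka}.

\section{Introduction.}

Let $M$ be a closed connected manifold of dimension $d+1\geq 2$, and let $\pi:T^*M\to M$ be the projection. We fix a smooth Hamiltonian $H(q,p)$, superlinear in $p$, such that $\partial^2_{pp}H$ is everywhere positive definite. We consider the open set of potentials
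$$
\cU=\{u\in C^\infty(M):\ u(q)+\min_pH(q,p)<0\ \text{ for all } q\},
$$
with the $C^\infty$ topology. For $u\in\cU$, the energy level $S_u=\{H+u=0\}$ meets each fiber along a strictly convex sphere, and the velocity $\partial_pH$ does not vanish on it.

A \textit{basic set} is a compact, transitive, locally maximal hyperbolic set of the flow on $S_u$ which is not reduced to a closed orbit. Each H\"older function on a basic set has a unique equilibrium state, which is ergodic \cite{BR}. The linearized flow acts on the quotient of $TS_u$ by the direction of the flow, hence such a measure has $2d$ Lyapunov exponents. Its spectrum is called \textit{simple} if they are pairwise distinct.

\begin{thm}\label{thm-ham}
There is a residual set of potentials $u\in\cU$ with the following property. For every basic set of $S_u$ and every H\"older function on it, the equilibrium state has simple Lyapunov spectrum.
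\end{thm}

The residual set depends neither on the basic set nor on the measure. It is described by conditions on the periodic and homoclinic orbits. When the whole energy level is hyperbolic, we obtain the following statement, which applies to all metrics of negative curvature.

\begin{thm}\label{thm-riem}
Let $\mathcal A$ be the set of smooth Riemannian metrics on $M$ with Anosov geodesic flow, or the intersection of this set with a conformal class. For a residual set of $g\in\mathcal A$, the equilibrium states of all H\"older functions have simple Lyapunov spectrum. For an open and dense set of $g\in\mathcal A$, the Liouville measure has simple Lyapunov spectrum.
\end{thm}

Let now $\sigma:\Sigma\to\Sigma$ be a two-sided subshift of finite type, with the distance $e^{-\min\{|n|:\,x_n\neq y_n\}}$. The \textit{local stable set} of $x$ consists of the points $y$ such that $y_n=x_n$ for all $n\geq0$, and the local unstable set is defined in the same way with $n\leq 0$. We call $(x_n)_{n<0}$ the past of $x$ and $(x_n)_{n\geq0}$ its future. An invariant probability measure has \textit{local product structure} if its restriction to each cylinder $\{x_0=i\}$ is equivalent to the product of its marginals on the past and on the future. Gibbs measures have this property. For a map $A:\Sigma\to GL(D,\R)$, we denote by $A^n(x)$, $n\in\Z$, the cocycle it generates.

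\begin{thm}\label{thm-coc}
Let $\kappa>0$, and consider the space of $\kappa$-H\"older maps from $\Sigma$ to $SL(D,\R)$, or to $GL(D,\R)$. For a residual set of maps $A$, the $D$ Lyapunov exponents are pairwise distinct for every non-atomic ergodic measure with local product structure. For each given such measure, they are pairwise distinct on an open and dense set of maps.
\end{thm}

Let us indicate the limits of these statements. The conjecture of \cite{V} also concerns non-uniformly hyperbolic bases and the codimension of the exceptional set, and we treat neither. In the pinched case, the open set of \cite{Mi} works for all equilibrium states at once, while we obtain openness for one measure at a time.

Section \ref{sec-loop} attaches linear maps to a homoclinic orbit and states the criterion, which is proved in Section \ref{sec-crit}. Theorem \ref{thm-ham} is proved in Section \ref{sec-pot}, and the two other theorems in Section \ref{sec-last}.

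\section{Loops and the Criterion.}\label{sec-loop}

A \textit{loop} consists of matrices $B$ and $A_n$, $n\in\Z$, in $GL(D,\R)$, such that
\begin{equation}\label{eq-loop}
\|A_n-B\|\leq C\rho^{|n|}
\end{equation}
for some $C>0$ and $\rho\in(0,1)$. A \textit{solution} is a sequence of vectors satisfying $v_{n+1}=A_nv_n$. A \textit{band} is a pair of numbers $0<a<b$, none of which is the modulus of an eigenvalue of $B$, such that $\rho b<a$. It determines a $B$-invariant splitting
$$
\R^D=E^-\oplus E\oplus E^+,
$$
corresponding to the moduli below $a$, between $a$ and $b$, and above $b$.

Let $\hat F$ be the space of solutions for which there exists $e\in E$ with
$$
v_{n+1}-B^ne=O(a^n)\quad\text{as } n\to+\infty,
$$
and let $\hat G$ be the space of solutions for which there exists $e\in E$ with
$$
v_{n}-B^ne=O(b^n)\quad\text{as } n\to-\infty.
$$
In both cases $e$ is unique. This defines linear maps $\omega:\hat F\to E$ and $\alpha:\hat G\to E$, whose kernels we denote by $F$ and $G$.

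\begin{lem}\label{lem-asym}
The maps $\omega$ and $\alpha$ are onto, $\dim F=\dim E^-$, and $\dim G=\dim E^+$. For fixed $C$ and $\rho$, these spaces and maps depend continuously on the loop, for the topology of convergence of each matrix.
\end{lem}

\begin{proof}
Consider the Banach space of sequences $(y_n)_{n\geq n_0}$ which are $O(a^n)$. Since $a$ is not the modulus of an eigenvalue, the operator $(y_n)\mapsto(y_{n+1}-By_n)$ is onto, and its kernel has the dimension of $E^-$. For large $n_0$, the operator $(y_n)\mapsto(y_{n+1}-A_ny_n)$ is a small perturbation of it, and has the same two properties. The sequence $B^{n-1}e+y_n$ is a solution if and only if
$$
y_{n+1}-A_ny_n=(A_n-B)B^{n-1}e.
$$
The right hand side is $O((\rho b)^n)$, hence belongs to our space. This proves the claims on $\omega$ and $F$. Both the operator and the right hand side depend continuously on the loop, in norm, because of (\ref{eq-loop}) and of the strict inequality $\rho b<a$. The continuity follows. Negative times are treated in the same way.
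\end{proof}

We call the band \textit{transverse} if $\hat G\cap F=G\cap\hat F=\{0\}$. Then $\hat G\cap\hat F$ has the dimension of $E$, the maps $\alpha$ and $\omega$ are isomorphisms from this space onto $E$, and we set
$$
\psi=\omega\circ(\alpha|_{\hat G\cap\hat F})^{-1}\in GL(E).
$$
We call the band \textit{degenerate} if it is transverse, if $\dim E\geq2$, and if $B|_E$ and $\psi$ preserve a common probability measure on the projective space $\PP E$. By Lemma \ref{lem-asym}, transversality is an open condition on the loop, and degeneracy is a relatively closed condition in this open set.

Degeneracy is not affected by the following three operations.
\begin{itemize}
\item[(i)] Moving the band without crossing the modulus of an eigenvalue. By the dimensions given in Lemma \ref{lem-asym}, this changes none of the spaces. It is thus enough to consider rational bands.
\item[(ii)] Replacing $A_n$ by $N_{n+1}A_nN_n^{-1}$ and $B$ by $NBN^{-1}$, where $N_n-N=O(\rho^{|n|})$. Since $\rho b<a$, this conjugates $\psi$ by $N$.
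\item[(iii)] Merging $A_1$ or $A_{-1}$ with $A_0$ and renumbering. This multiplies $\psi$ by $B$ on one side.
\end{itemize}

Let us say that a matrix is \textit{typical} if its eigenvalues are simple, and if two of them have the same modulus only when they are complex conjugate with an argument outside $\pi\mathbb Q$. The powers of a typical matrix are typical. Typical matrices are dense in $GL(D,\R)$ and in $SL(D,\R)$. They are also dense among hyperbolic symplectic matrices, which have the form $\mathrm{diag}(S,{}^tS^{-1})$ in a suitable symplectic basis.

\begin{lem}\label{lem-break}
Consider a loop with values in $\mathcal G=GL(D,\R)$, $SL(D,\R)$ or $Sp(D,\R)$, and a band, with $a>1$ in the symplectic case. Assume that $B$ is typical. Fix $j\in\Z$, and let $A_j$ vary in $\mathcal G$, the other matrices being fixed. The values of $A_j$ for which the band is degenerate form a nowhere dense set.
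\end{lem}

\begin{proof}
We may assume that $\dim E\geq2$. The space $E$ is a direct sum of $B$-invariant lines and planes $L_1,\dots,L_s$ associated with distinct moduli. By Poincar\'e recurrence, a $B$-invariant probability measure on $\PP E$ is carried by the disjoint sets $\PP L_i$. Each of them is a point or a circle on which $B$ acts as an irrational rotation. The support of the measure is therefore a union of some of these sets. If $\psi$ preserves the measure and $s\geq2$, then $\psi L_i=L_{i'}$ for some $i,i'$. If $s=1$, then $E$ is a plane and $\psi$ preserves the conformal structure of $B|_E$. In both cases, $\psi$ belongs to a proper algebraic subset of $GL(E)$, determined by $B$ and invariant under multiplication by scalars.

Let us identify $G\subset\hat G$ with their values at time $j$, and $F\subset\hat F$ with their values at time $j+1$. These subspaces of $\R^D$ do not depend on $A_j$. If $S\in\mathcal G$ preserves $G$ and $\hat G$, and induces $\bar S$ on $\hat G/G\simeq E$, then replacing $A_j$ by $A_jS$ replaces $\psi$ by $\psi\bar S$.

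Each $\bar S\in SL(E)$ close to the identity is induced by such a matrix $S$ close to the identity. This is clear in the first two groups. In the symplectic case, the solutions in $\hat G$ tend to zero as $n\to-\infty$ because $a>1$, hence $\hat G$ is isotropic. We then lift $\bar S$ to an automorphism of a Lagrangian subspace containing $\hat G$, and extend it symplectically.

We conclude that each degenerate value of $A_j$ is a limit of non-degenerate ones. Since the degenerate values form a relatively closed subset of an open set, they are nowhere dense.
\end{proof}

Let $A:\Sigma\to GL(D,\R)$ be $\kappa$-H\"older. Let $w$ and $c$ be two words starting with the same symbol $i$, such that $wi$ and $ci$ are admissible, and let $\ell=|w|$ be the length of $w$. We consider the points
$$
o=\dots ww\cdot ww\dots,\qquad z=\dots ww\cdot c\,ww\dots,\qquad z'=\sigma^{|c|}z,
$$
where the dot precedes the coordinate of index zero. The \textit{loop of $(w,c)$} is defined by $B=A^\ell(o)$, $A_0=A^{|c|}(z)$, and
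$$
A_{-n}=A^\ell(\sigma^{-n\ell}z),\qquad A_n=A^\ell(\sigma^{(n-1)\ell}z')\qquad\text{for } n\geq1.
$$
It satisfies (\ref{eq-loop}) with $\rho=e^{-\kappa\ell}$. Our criterion is the following.

\begin{prop}\label{prop-crit}
Let $\mu$ be a non-atomic ergodic measure with local product structure, and let $\lambda$ be a Lyapunov exponent of $(A,\mu)$ of multiplicity $m\geq2$. For each small enough $\chi>0$, there exist words $w$ and $c$ such that $z$ is not periodic and such that
$$
\big(e^{(\lambda-\chi/2)\ell},\,e^{(\lambda+\chi/2)\ell}\big)
$$
is a degenerate band of the loop of $(w,c)$.
\end{prop}

\section{Proof of the Criterion.}\label{sec-crit}

Multiplying $A$ by $e^{-\lambda}$, we assume that $\lambda=0$. We take $\chi\leq\kappa/2$ such that the other exponents have absolute value larger than $3\chi$, and set $\eps=\chi/100$. We write $\R^D=\R^{d_-}\times\R^m\times\R^{d_+}$, where $d_-$ and $d_+$ are the numbers of negative and of positive exponents. The components of vectors and the blocks of block diagonal matrices carry the superscripts $-,0,+$.

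\step{regular points.}
The Oseledets--Pesin reduction theorem and the tempering lemma, see \cite{KM}, provide measurable maps $P(x)\in GL(D,\R)$ and $K(x)\geq1$, defined on an invariant set of full measure, with the following properties. The matrix $\Delta(x)=P(\sigma x)A(x)P(x)^{-1}$ is block diagonal, it is uniformly bounded as well as its inverse, and
\begin{gather}
\|\Delta^-(x)\|\leq e^{-2\chi},\quad \|\Delta^+(x)^{-1}\|\leq e^{-2\chi},\quad \|\Delta^0(x)^{\pm1}\|\leq e^{\eps},\label{eq-pesin}\\
\|P(x)^{\pm1}\|\leq K(x),\qquad K(\sigma^{\pm1}x)\leq e^\eps K(x).\label{eq-temp}
\end{gather}

For a constant $K\geq1$, let $\cR_K$ be the set of points $y\in\Sigma$ for which there exist matrices $P_n$, $n\in\Z$, with $\|P_n^{\pm1}\|\leq Ke^{\eps|n|}$, such that $\Delta_n=P_{n+1}A(\sigma^ny)P_n^{-1}$ is block diagonal and satisfies the weaker bounds
\begin{equation}\label{eq-reg}
\|\Delta_n^-\|\leq e^{-\chi},\quad \|(\Delta_n^+)^{-1}\|\leq e^{-\chi},\quad \|(\Delta_n^0)^{\pm1}\|\leq e^{2\eps}.
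\end{equation}
The set $\cR_K$ is closed, by diagonal extraction, and $\sigma^{\pm1}\cR_K\subset\cR_{Ke^\eps}$. The union $\cR$ of these sets is invariant and has full measure.

For $y\in\cR$, let $E^-(y)$, $E(y)$, $E^+(y)$ be the images under $P_0^{-1}$ of the three factors of $\R^D$. They do not depend on the choice of the $P_n$. Indeed, $E(y)$ consists of the vectors such that $A^n(y)v=O(e^{\chi|n|/2})$ in both time directions, and $E^\mp(y)$ of those such that $A^n(y)v=O(e^{-\chi|n|/2})$ as $n\to\pm\infty$. These spaces are thus invariant under the cocycle. By the same extraction argument, they are continuous on each $\cR_K$. For $y\in\cR_K$ and $v\in E(y)$, we have
\begin{equation}\label{eq-central}
K^{-2}e^{-3\eps|n|}|v|\leq|A^n(y)v|\leq K^2e^{3\eps|n|}|v|.
\end{equation}

\step{holonomies.}
Although $E(y)$ depends on both the past and the future of $y$, it can be transported along stable sets.

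\begin{lem}\label{lem-hol}
Let $y,y'\in\cR_K$ belong to the same local stable set. For each $v\in E(y)$, there is a unique $v'=H^s_{y,y'}v\in E(y')$ such that
$$
A^n(y)v-A^n(y')v'=O(e^{-\chi n/2})\quad\text{as } n\to+\infty.
$$
The linear map $H^s_{y,y'}$ has norm at most $CK^4$, where $C$ does not depend on $K$. It depends continuously on the pair $(y,y')$ in $\cR_K\times\cR_K$.
\end{lem}

\begin{proof}
Uniqueness follows from (\ref{eq-central}). Assume that $|v|=1$, let $P_n$ and $\Delta_n$ be associated with $y'$, and set $\xi_n=P_nA^n(y)v$. For $n\geq0$ we have $|\xi_n|\leq K^3e^{4\eps n}$, and $\xi_{n+1}=\Delta_n\xi_n+f_n$ with
$$
f_n=P_{n+1}\big(A(\sigma^ny)-A(\sigma^ny')\big)A^n(y)v,\qquad |f_n|\leq CK^3e^{(4\eps-\kappa)n}.
$$
We estimate the three components, using that $\kappa-8\eps>\chi$. Summing forward gives $|\xi_n^-|\leq CK^3e^{-\chi n}$. Since $\xi_n$ grows more slowly than $e^{\chi n}$, we have
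$$
\xi_n^+=-\sum_{j\geq n}(\Delta_j^+\cdots\Delta_n^+)^{-1}f_j^+,
$$
hence $|\xi_n^+|\leq CK^3e^{-\chi n}$. Finally, the sequence $(\Delta^0_{n-1}\cdots\Delta^0_0)^{-1}\xi^0_n$ has increments bounded by $CK^3e^{(6\eps-\kappa)n}$. It converges to some $\zeta\in\R^m$, and
$$
|\xi_n^0-\Delta^0_{n-1}\cdots\Delta^0_0\,\zeta|\leq CK^3e^{(8\eps-\kappa)n}.
$$
The vector $v'=P_0^{-1}(0,\zeta,0)$ therefore satisfies
\begin{equation}\label{eq-hol}
|A^n(y)v-A^n(y')v'|\leq CK^4e^{(\eps-\chi)n}\quad\text{for all } n\geq0.
\end{equation}
This proves existence, and the case $n=0$ gives the bound on the norm. The inequalities (\ref{eq-hol}) pass to the limit along converging sequences $(y,y',v,v')$, so that continuity follows from uniqueness.
\end{proof}

Uniqueness also gives $H^s_{y,y}=\mathrm{Id}$ and
$$
H^s_{y',y''}H^s_{y,y'}=H^s_{y,y''},\qquad A(y')H^s_{y,y'}=H^s_{\sigma y,\sigma y'}A(y).
$$
Reversing time, we obtain maps $H^u_{y,y'}$ with the same properties, for points of $\cR$ in the same local unstable set.

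\step{invariant measures.}
We use the following form of Ledrappier's theorem \cite{L}, see also \cite{AV2}. Let $T$ be an invertible ergodic transformation of a standard probability space, and let $\hat A$ be a map with values in $GL(m,\R)$ such that $\log\|\hat A^{\pm1}\|$ are integrable. Let $\mathcal B_0$ be a $\sigma$-algebra whose iterates generate, such that $T^{-1}\mathcal B_0\subset\mathcal B_0$ and $\hat A$ is $\mathcal B_0$-measurable. If all the exponents of $\hat A$ are equal, then each measurable family of probability measures on $\PP\R^m$ satisfying $\hat A(x)_*\hat\nu_x=\hat\nu_{Tx}$ almost everywhere coincides almost everywhere with a $\mathcal B_0$-measurable one.

\begin{lem}\label{lem-inv}
There exist an invariant set $\Omega\subset\cR$ of full measure and probability measures $\nu_x$ on $\PP E(x)$, $x\in\Omega$, with the following properties. We have $A(x)_*\nu_x=\nu_{\sigma x}$. If $x,y\in\Omega$ belong to the same local stable set, then $(H^s_{x,y})_*\nu_x=\nu_y$. If they belong to the same local unstable set, then $(H^u_{x,y})_*\nu_x=\nu_y$.
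\end{lem}

\begin{proof}
The probability measures on $\Sigma\times\PP\R^D$ which project to $\mu$ and are carried by the bundle $\PP E$ form a non-empty compact convex set, preserved by the projective cocycle. We take a fixed point and disintegrate it. This gives a family $\nu_x$ with the first property.

Fix an integer $K$ such that $\mu(\cR_K)>0$. Let $Y$ be the closed set of points whose local stable set meets $\cR_K$. For $x\in Y$, choose a point $s(x)\in\cR_K$ in the local stable set of $x$, and an isometric identification of $E(s(x))$ with $\R^m$. We make these choices measurably and as functions of the future of $x$. Let $T=\sigma^r$ be the first return map to $Y$. The return time $r$ depends only on the future. For $x\in Y\cap\cR$, set $h(x)=H^s_{x,s(x)}$ and
$$
\hat A(x)=h(Tx)\,A^{r}(x)\,h(x)^{-1}=H^s_{\sigma^rs(x),\,s(Tx)}\,A^r(s(x))|_{E(s(x))},
$$
where $r=r(x)$. The last expression shows that $\hat A$ depends only on the future. Since $\sigma^rs(x)\in\cR_{Ke^{\eps r}}$, Lemma \ref{lem-hol} bounds $\log\|\hat A^{\pm1}\|$ by a constant multiple of $r$, which is integrable on $Y$.

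The first expression shows that $\hat A$ is measurably conjugate to the cocycle induced by $A|_E$, whose exponents all vanish. The exponents of $\hat A$ vanish as well, as one sees by computing them along the times of return to a set where $h^{\pm1}$ is bounded. We can thus apply Ledrappier's theorem, with the $\sigma$-algebra of the future, to the family $h(x)_*\nu_x$. Outside a null subset of $Y$, this measure depends only on the future of $x$. This is the invariance under $H^s$.

The sets $Y$ cover $\cR$ as $K$ increases. We argue in the same way for $H^u$, and remove the orbits of the countably many null sets encountered.
\end{proof}

\step{insertion of words.}
Periodic orbits have measure zero, so that Lemma \ref{lem-inv} says nothing about them directly. We will approach one by points of $\Omega$ which stay in a fixed set $\cR_K$.

A \textit{cycle at $i$} is a word $w$ starting with $i$ such that the cylinder defined by $wi$ has positive measure. By the local product structure, a concatenation of cycles at $i$ is a cycle at $i$. If $x_0=i$, we set
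$$
x^w=\dots x_{-2}x_{-1}\cdot w\,x_0x_1\dots
$$

\begin{lem}\label{lem-ins}
For almost every $x$, we have $x^w\in\Omega$ for all cycles $w$ at $x_0$.
\end{lem}

\begin{proof}
There are countably many cycles, so we can fix $i$ and $w$. Let $\mu^-$ and $\mu^+$ be the marginals of the restriction of $\mu$ to $\{x_0=i\}$. The map $x\mapsto x^w$ does not change the past. By Fubini's theorem, it is enough to show that $\mu^+(wZ)=0$ implies $\mu^+(Z)=0$, for each Borel set $Z$ of futures starting with $i$. If $\mu^+(wZ)=0$, then by invariance the set of points whose future is in $Z$ and whose past ends with $w$ has measure zero. The pasts ending with $w$ have positive $\mu^-$ measure, hence $\mu^+(Z)=0$.
\end{proof}

\begin{lem}\label{lem-shadow}
There exist a point $x$ satisfying the conclusion of Lemma \ref{lem-ins}, two cycles $w$ and $c$ at $x_0$, and a constant $K$, such that $c$ is not a prefix of $www\dots$ and such that
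$$
\dots x_{-2}x_{-1}\,w'\cdot w''\,x_0x_1\dots\ \in\ \cR_K
$$
for all finite concatenations $w'$ and $w''$ of copies of $w$ and $c$.
\end{lem}

\begin{proof}
We rely on the persistence of dominated splittings, which is proved with invariant cones. In our setting it gives a number $\eta>0$ with the following property. If each matrix of a sequence $(M_n)_{n\in\Z}$ is $\eta$-close to a value of $\Delta(\cdot)$, then there are matrices $S_n$ with $\|S_n^{\pm1}\|\leq2$ such that $S_{n+1}M_nS_n^{-1}$ is block diagonal and satisfies (\ref{eq-reg}). The margin between (\ref{eq-pesin}) and (\ref{eq-reg}) is used here.

Fix $K_0$ such that the set where $K(\cdot)\leq K_0$ has positive measure. Given a large integer $N$, we choose in it a subset $Z$ of positive measure, on which the coordinates of indices in $[-N,N]$ are constant and on which $P$ has oscillation at most $1/N$. We pick $x\in Z$ in the support of $\mu$, satisfying Lemma \ref{lem-ins}, returning infinitely often to $Z$, and whose future is not periodic. Almost every point of $Z$ is suitable. Let $\ell>N$ be a return time and $w=x_0\dots x_{\ell-1}$. Let $\ell'>\ell$ be a return time so large that $c=x_0\dots x_{\ell'-1}$ is not a prefix of $www\dots$ Both words are cycles.

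A point $y$ as in the statement is made of pieces of the orbit of $x$: its past, its future, and the segments $w$ and $c$. Let $x^{(n)}$ be the point of the orbit of $x$ which corresponds to the coordinate $n$ of $y$ in this decomposition. Let $r_n$ be the distance from $n$ to the nearest junction between two pieces. As $0$ is a junction, we have $r_n\leq|n|$.

The pieces begin and end at points of $Z$, and they are longer than $N$. So $\sigma^ny$ and $x^{(n)}$ have the same coordinates of indices $|j|<N+r_n$, and (\ref{eq-temp}) gives $K(x^{(n)})\leq K_0e^{\eps r_n}$. We deduce that
$$
\big\|P(\sigma x^{(n)})A(\sigma^ny)P(x^{(n)})^{-1}-\Delta(x^{(n)})\big\|\leq CK_0^2e^{2\eps r_n}e^{-\kappa(N+r_n)}\leq CK_0^2e^{-\kappa N}.
$$
We have $x^{(n+1)}=\sigma x^{(n)}$ unless $n+1$ is a junction. In that case both points belong to $Z$, and $P(x^{(n+1)})P(\sigma x^{(n)})^{-1}$ is within $K_0/N$ of the identity. For large $N$, the matrix
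$$
M_n=P(x^{(n+1)})A(\sigma^ny)P(x^{(n)})^{-1}
$$
is thus $\eta$-close to $\Delta(x^{(n)})$ for all $n$. The matrices $P_n=S_nP(x^{(n)})$ show that $y\in\cR_{2K_0}$.
\end{proof}

\step{end of the proof of proposition \ref{prop-crit}.}
Let $x,w,c,K$ be given by Lemma \ref{lem-shadow}. We write $x^-$ and $x^+$ for the past and the future of $x$, and define
$$
y_{k,l}=x^-w^k\cdot w^lx^+,\qquad z_k=x^-w^k\cdot c\,w^kx^+,\qquad z_k'=x^-w^kc\cdot w^kx^+ .
$$
All these points belong to $\Omega\cap\cR_K$. As $k,l\to\infty$, they converge to $o$, $z$ and $z'$, which therefore belong to $\cR_K$. The point $z$ has the same past as $o$ but is different from $o$, hence it is not periodic.

We set $y_k=y_{k,k}$. Since $\sigma^\ell y_k=y_{k+1,k-1}$ and $\sigma^{|c|}z_k=z'_k$, Lemma \ref{lem-inv} shows that $\nu_{y_k}$ is invariant under the two automorphisms
$$
H^s_{y_{k+1,k},\,y_k}\;H^u_{y_{k+1,k-1},\,y_{k+1,k}}\;A^\ell(y_k)
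\qquad\text{and}\qquad
H^s_{z'_k,\,y_k}\;A^{|c|}(z_k)\;H^u_{y_k,\,z_k}
$$
of $E(y_k)$. By Lemma \ref{lem-hol}, they converge to the automorphisms
$$
B|_{E(o)}\qquad\text{and}\qquad \psi_0=H^s_{z',o}\,A^{|c|}(z)\,H^u_{o,z}
$$
of $E(o)$. Any accumulation point of the measures $\nu_{y_k}$ is a probability measure on $\PP E(o)$ invariant under both.

It remains to identify $\psi_0$. The spaces $E^-(o)$, $E(o)$, $E^+(o)$ are invariant under $B$. The corresponding eigenvalues have moduli at most $e^{(\eps-\chi)\ell}$, in $[e^{-3\eps\ell},e^{3\eps\ell}]$, and at least $e^{(\chi-\eps)\ell}$ respectively. As $\chi<\kappa$, the pair $(e^{-\chi\ell/2},e^{\chi\ell/2})$ is a band, and $E=E(o)$ has dimension $m\geq2$.

Let us identify solutions with their values at time $0$. We have $E^+(z)\subset G$ and $E^-(z)\subset F$. By the definition of the holonomies, $E(z)\subset\hat G\cap\hat F$, and on this space
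$$
\alpha=H^u_{z,o},\qquad\omega=H^s_{z',o}A^{|c|}(z).
$$
In view of the dimensions given by Lemma \ref{lem-asym}, we obtain
$$
G=E^+(z),\quad \hat G=E(z)\oplus E^+(z),\quad F=E^-(z),\quad\hat F=E^-(z)\oplus E(z).
$$
The band is thus transverse, with $\psi=\psi_0$, and it is degenerate.
\qed

\section{Perturbations by Potentials.}\label{sec-pot}

A potential acts on all the orbits passing above its support. We first locate a piece of orbit which can be perturbed alone. For periodic orbits, such times are called neat in \cite{Be}.

\begin{lem}\label{lem-neat}
Let $\gamma$ be a hyperbolic periodic orbit in $S_u$, and let $\Gamma$ be either $\gamma$ or an orbit homoclinic to $\gamma$. There is a point $y\in\Gamma$ which is the only point of $\Gamma\cup\gamma$ in its fiber.
\end{lem}

\begin{proof}
The fibers of $S_u$ are strictly convex. So, for each $y\in S_u$, there is exactly one other point $\iota(y)$ in the same fiber of $S_u$ whose velocity is collinear to that of $y$, and the two velocities have opposite directions. The map $\iota$ is a smooth involution without fixed points.

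The projections of $\Gamma$ and of $\Gamma\cup\gamma$ have only countably many crossings with non-collinear velocities, since the corresponding pairs of times are isolated. If the lemma were false, we would have $\iota(y)\in\Gamma\cup\gamma$ for a dense set of $y\in\Gamma$. The compact set $\Gamma\cup\gamma$ would then be invariant under $\iota$. This implies that $\iota(\gamma)=\gamma$, because in the homoclinic case $\gamma$ is the set of points at which $\Gamma\cup\gamma$ is not locally connected. Since $\pi\circ\iota=\pi$ and $\iota$ reverses the velocities, it reverses the orientation of the circle $\gamma$. It thus has a fixed point, a contradiction.
\end{proof}

By compactness, the part of $\Gamma\cup\gamma$ lying above a small neighborhood of $\pi(y)$ is contained in a short arc of $\Gamma$.

We now recall the normal form of \cite[Theorem 1 and the discussion following it]{AB}. Consider a point of $S_u$. There are a local symplectic change of coordinates preserving the vertical fibration, a positive function $\theta(q)$, and $\delta>0$, such that the orbit starting at this point is $q=(t,0)$, $p=0$ for $t\in[0,\delta]$, and
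\begin{equation}\label{eq-nf}
\frac{H+u}{\theta}=f(q)+p_0+\frac12\beta(q_0)p_0^2+\frac12|p_*|^2+O_3(q_*,p).
\end{equation}
Here $q=(q_0,q_*)$ and $p=(p_0,p_*)$ belong to $\R\times\R^d$, and $f$ vanishes to first order along the orbit. Since the change of coordinates is fibered, potentials remain potentials. The division by $\theta$ only reparametrizes the orbits of $S_u$.

Let $T\in Sp(2d,\R)$ be the differential of the transition map from $\{q_0=0\}$ to $\{q_0=\delta\}$ inside the energy level, in the coordinates $(q_*,p_*)$. The next lemma is due to Rifford and Ruggiero \cite{RR}, with the correction of \cite{AB}. We include the short proof.

\begin{lem}\label{lem-control}
Consider the potentials which are supported in a given neighborhood of the open segment $(0,\delta)\times\{0\}$, vanish to first order on this segment, and belong to a given $C^\infty$ neighborhood of zero. The set of matrices $T$ obtained by adding them to $u$ has non-empty interior in $Sp(2d,\R)$.
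\end{lem}

\begin{proof}
By (\ref{eq-nf}), we have $T=\Phi(\delta)$, where
$$
\Phi'=\begin{bmatrix}0&I\\-R(t)&0\end{bmatrix}\Phi,\qquad\Phi(0)=I,\qquad R(t)=\partial^2_{q_*q_*}f(t,0).
$$
Let $W(t)$ be a symmetric matrix with compact support in $(0,\delta)$, and let $\tau(q_*)$ be a cutoff function equal to $1$ near $0$. Adding the potential $\frac12\theta(q)\tau(q_*)\langle W(q_0)q_*,q_*\rangle$ replaces $R$ by $R+W$. After a first small perturbation of this kind, we can assume that $R(t_0)$ has simple eigenvalues at some time $t_0\in(0,\delta)$. It is then enough to check that $W\mapsto T$ is a submersion at $W=0$.

Its differential is
$$
W\longmapsto T\int_0^\delta\Phi^{-1}\begin{bmatrix}0&0\\-W&0\end{bmatrix}\Phi\,dt.
$$
Let $Z_0$ be an element of the symplectic Lie algebra which is orthogonal to all these integrals for the trace form. Write
$$
Z(t)=\Phi(t)Z_0\Phi(t)^{-1}=\begin{bmatrix}Z_1&Z_2\\Z_3&-{}^tZ_1\end{bmatrix},
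$$
with $Z_2$ and $Z_3$ symmetric. The orthogonality means that $Z_2\equiv0$. Differentiating $Z$ gives
$$
Z_2'=-Z_1-{}^tZ_1,\qquad Z_1'=Z_3+Z_2R,\qquad Z_3'=-RZ_1-{}^tZ_1R.
$$
The first equation shows that $Z_1$ is antisymmetric. The second one then shows that $Z_3\equiv0$, and the third one that $Z_1$ commutes with $R$. An antisymmetric matrix commuting with $R(t_0)$ is zero. So $Z(t_0)=0$, and $Z_0=0$.
\end{proof}

\step{proof of theorem \ref{thm-ham}.}
A \textit{configuration} for $u$ consists of the following objects:
\begin{itemize}
\item a hyperbolic periodic orbit $\gamma\subset S_u$ and a transverse homoclinic orbit $\Gamma$;
\item a section at a point $o\in\gamma$, with a Darboux chart, and a positive iterate $\mathcal P$ of its return map;
\item two points $z$ and $z'$ of $\Gamma$, in this order, on the local unstable and stable manifolds of $o$ in the section.
\end{itemize}
It defines a symplectic loop. We take $B=d\mathcal P(o)$, we take for $A_0$ the differential of the transition from $z$ to $z'$, and we set
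$$
A_{-n}=d\mathcal P(\mathcal P^{-n}z),\qquad A_n=d\mathcal P(\mathcal P^{n-1}z')\qquad\text{for } n\geq1.
$$
Let $\rho(B)$ be the largest modulus of a stable eigenvalue of $B$. The estimate (\ref{eq-loop}) holds for each $\rho>\rho(B)$. We only consider bands such that
\begin{equation}\label{eq-band}
a>1,\qquad \rho(B)\,b<a.
\end{equation}
By the operations (ii) and (iii) of Section \ref{sec-loop}, the existence of such a degenerate band does not depend on the section or on the chart. We can therefore take the sections in a fixed countable family of hypersurfaces of $T^*M$.

\medskip
We claim that, for a residual set of $u\in\cU$, no configuration has a degenerate band satisfying (\ref{eq-band}).

By the stable manifold theorem and the implicit function theorem, each configuration has a locally unique continuation to the nearby potentials. Along this continuation the loop varies continuously, with locally uniform constants in (\ref{eq-loop}). As in the proof of the Kupka--Smale theorem, separability implies that countably many continuations, each defined on an open subset of $\cU$, contain all the configurations of all potentials. Let us fix one of them and a rational pair $(a,b)$. The potentials for which this pair is a transverse band satisfying (\ref{eq-band}) form an open set. Those for which it is degenerate form a relatively closed subset, and we have to show that this subset has empty interior.

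We make two successive perturbations, both arbitrarily small. First we apply Lemma \ref{lem-control} on a short segment of $\gamma$ given by Lemma \ref{lem-neat}. The orbit $\gamma$ is preserved, and its linearized first return map can be placed anywhere in some open set. We make it typical, and then $B$ is typical.

Next we apply Lemma \ref{lem-control} on a short segment of the continued homoclinic orbit $\Gamma$, given by Lemma \ref{lem-neat} and disjoint from the section. The orbits $\gamma$ and $\Gamma$ are preserved, as well as $B$ and all the matrices $A_n$ but one. The remaining matrix can be placed anywhere in some open subset of $Sp(2d,\R)$. By Lemma \ref{lem-break}, we can make the band non-degenerate. The claim is proved.

\medskip
Let now $u$ belong to this residual set, and let $\Lambda\subset S_u$ be a basic set. We use Bowen's coding \cite{Bo}. It provides a transitive subshift of finite type $\Sigma$, smooth discs $\mathcal D_i$ transverse to the flow, and a finite-to-one H\"older map $\Pi:\Sigma\to\Lambda$ with $\Pi(x)\in\mathcal D_{x_0}$. The flow carries $\Pi(x)$ to $\Pi(\sigma x)$ in a positive time which is a H\"older function of $x$. The equilibrium state of a H\"older function on $\Lambda$ is the image of the suspension of a Gibbs measure $\mu$ on $\Sigma$, see \cite{BR}. The measure $\mu$ is ergodic, non-atomic, and has local product structure.

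Let $A(x)$ be the differential at $\Pi(x)$ of the transition map from $\mathcal D_{x_0}$ to $\mathcal D_{x_1}$, in Darboux charts. This is a H\"older symplectic cocycle. Its exponents are those of the equilibrium state multiplied by the mean transition time. They are non-zero and symmetric with respect to $0$. If they are not pairwise distinct, there is thus a multiple exponent $\lambda>0$.

By uniform hyperbolicity, there is $\kappa'>0$ such that $\rho(A^\ell(o))\leq e^{-\kappa'\ell}$ whenever $\sigma^\ell o=o$. We apply Proposition \ref{prop-crit} with $\chi<\min(\lambda,\kappa')$, and obtain words $w,c$ and a degenerate band satisfying (\ref{eq-band}). Let $\gamma$ and $\Gamma$ be the orbits of $\Pi(o)$ and $\Pi(z)$. They are distinct. Otherwise, $\Pi$ would map the infinite orbit of $z$ into the finite set where $\gamma$ meets the discs. So $\Gamma$ is homoclinic to $\gamma$, and it is transverse because it lies in a hyperbolic set. Up to the operation (iii), the loop of $(w,c)$ is the loop of a configuration. This contradicts the claim.
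\qed

\section{The Riemannian case and the case of cocycles.}\label{sec-last}

Both remaining theorems contain an openness statement, which comes from the following remark. Consider a family of cocycles and of ergodic measures depending continuously on a parameter in a Baire space, with exponents $\lambda_1\geq\lambda_2\geq\cdots$. The sum
$$
\lambda_1+\dots+\lambda_j=\inf_{n\geq1}\frac1n\int\log\|\wedge^jA^n\|\,d\mu
$$
is an upper semi-continuous function of the parameter. So all the exponents are continuous at each point of a residual set. If the spectrum is simple at such a point, then it is simple in a neighborhood. As a consequence, if the spectrum is simple on a residual set of parameters, then it is simple on an open and dense set.

\step{proof of theorem \ref{thm-riem}.}
Given a metric $g$, we take $H=(|p|_g^2-1)/2$. Then $S_u$ is the unit cotangent bundle of the metric $(1-2u)g$, and these metrics describe the conformal class of $g$ as $u$ varies in $\cU$. By the Maupertuis principle, the flow of $H+u$ on $S_u$ is a reparametrization of the geodesic flow of this metric. Loops are defined in terms of transition maps, and do not depend on the parametrization. The claim of Section \ref{sec-pot} thus holds on a residual subset of each conformal class.

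It also holds on a residual subset of the space of all metrics. Indeed, the continuation argument applies with the metric as a parameter, and conformal perturbations suffice to show that each exceptional set has empty interior.

An Anosov geodesic flow is transitive, hence the whole unit cotangent bundle is a basic set. The last part of the proof of Theorem \ref{thm-ham}, applied to the geodesic flow, gives the first statement. The Liouville measure is the equilibrium state of the negative of the logarithmic unstable Jacobian, which is H\"older \cite{BR}, and it depends continuously on the metric. The second statement follows from the remark above, applied to the time one map of the linearized flow.
\qed

\step{proof of theorem \ref{thm-coc}.}
There are countably many choices of words $(w,c)$ such that $z$ is not periodic, and of rational pairs $(a,b)$. Let us fix one. The maps $A$ for which $(a,b)$ is a degenerate band of the loop of $(w,c)$ form a relatively closed subset of an open set. We check that this subset has empty interior.

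Multiplying $A$, on a fixed cylinder, by a constant matrix close to the identity is a small perturbation in the H\"older norm. We first do so on a cylinder containing exactly one point of the orbit of $o$, in such a way that $B$ becomes typical. We then do so on a cylinder which contains $z$ and no other point of the orbits of $z$ and $o$. This changes only $A_0$, which can take all the nearby values in the group. By Lemma \ref{lem-break}, the band can be made non-degenerate.

For a residual set of maps $A$, none of these loops has a degenerate band. Proposition \ref{prop-crit} gives the first statement, and the remark above gives the second one.
\qed

\end{document}
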